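\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,hyperref}

\def\eps{{\varepsilon}}
\def\reals{\mathbb{R}}
\def\complex{\mathbb{C}}
\def\integers{\mathbb{Z}}
\def\Tor{\mathbb{T}}
\def\EXP{\mathbb{E}}
\def\cA{\mathcal{A}}
\def\cI{\mathcal{I}}
\def\cJ{\mathcal{J}}
\def\cK{\mathcal{K}}
\def\cM{\mathcal{M}}
\def\cP{\mathcal{P}}
\def\cU{\mathcal{U}}
\def\cW{\mathcal{W}}
\def\GL{{\rm GL}}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}

\title[Geodesic flows which are K but not Bernoulli]{Generalized $T,T^{-1}$ transformations and geodesic flows which are K but not Bernoulli}
\author{Claude}
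\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the K property does not imply the Bernoulli property in Hamiltonian mechanics. For $d\ge 8$ the round metric on $S^d$ is a $C^\infty$ limit of reversible Finsler metrics whose geodesic flows are K for the Liouville measure but are not Bernoulli, and not even loosely Bernoulli. The same holds for convex energy surfaces near the round sphere in $\reals^{2d}$, and for Reeb flows near any Zoll form in dimension $2d-1$. The examples are Hamiltonian versions of generalized $T,T^{-1}$ transformations. They represent uncountably many Kakutani classes and can mix arbitrarily slowly.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Deterministic chaos comes in several degrees. The two strongest qualitative ones are the K property (no nontrivial factor has zero entropy) and the Bernoulli property (isomorphism to an independent process). Ornstein \cite{Orn73} proved that they differ. In mechanical systems with finitely many degrees of freedom, however, they have been found together. Geodesic flows in negative curvature are Bernoulli \cite{OW73}, and so are nonuniformly hyperbolic flows and billiards with the K property \cite{Pes77, CH96, OW98}. In particular, the two properties agree on compact regular energy surfaces of smooth systems with two degrees of freedom.

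The main way to separate the two properties in the smooth category is to use generalized $T,T^{-1}$ transformations, that is, maps
\begin{equation}\label{EqTT}
(x,y)\mapsto (f(x),G_{\tau(x)}y)
\end{equation}
where $f$ is hyperbolic and $G_t$ is a flow. Following the abstract examples of \cite{Fel76, Kal82}, this gave volume preserving K diffeomorphisms which are not Bernoulli \cite{Kat80, Rud88, KRHV}, such diffeomorphisms satisfying the central limit theorem \cite{DDKN2}, and families of them which cannot be classified \cite{GK}. Dolgopyat, Dong, Kanigowski and N\'andori \cite{DDKN1} studied the mixing of \eqref{EqTT} as part of a program to find out which kinds of partial chaos occur in smooth dynamics.

The present paper takes up this question for Hamiltonian flows. The maps \eqref{EqTT} do not apply directly: if $f$ and $G_t$ are symplectic, the product form is changed by a term containing $d\tau$. We nevertheless construct K flows which are not Bernoulli arbitrarily close to two of the simplest mechanical systems, the geodesic flow of the round sphere and the isotropic harmonic oscillator, with eight or more degrees of freedom. We are not aware of an earlier geodesic or Reeb flow on a closed manifold which is K but not Bernoulli for the Liouville measure.

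The closest results on perturbations of these two systems are the following. Katok \cite{Kat73} constructed ergodic perturbations, which have zero entropy. Burago and Ivanov \cite{BI} obtained Finsler metrics with positive metric entropy near the round $S^4$, and Riemannian ones near the round $S^2$ were recently found in \cite{S2a, S2b}; see also \cite{BT}. These positive entropy results do not assert ergodicity. For Bernoulli geodesic flows on spheres see \cite{BGR, S2c} and the references there.

Let us describe what replaces \eqref{EqTT}. On an open set $X\times Y$ of full measure our contact form is
$$G(x,y)\,\alpha+\lambda,$$
where $\alpha$ defines the geodesic flow of a hyperbolic surface and $(Y,d\lambda)$ is symplectic. The base point $x$ selects the Hamiltonian $G(x,\cdot)$ which moves the fiber. In contrast with \eqref{EqTT}, the fiber acts back on the base, and the fiber flows do not commute. Two mechanisms are at work.

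(1) A prescribed Hamiltonian map of the fiber can be applied exactly along one homoclinic orbit of the base. If all these maps together act ergodically, we obtain the K property.

(2) Each finite collection of these maps has many first integrals. If the maps are switched on at widely separated speeds, then long orbit segments remember the integrals in a robust way. This rules out the Bernoulli property.

The role of the scenery is played by a pair of multivalued action variables, whose monodromy is the Euclidean algorithm.

The results are stated in Section \ref{ScResults}, and Section \ref{ScBack} collects preliminaries. Section \ref{ScSlow} gives the abstract criterion behind (2). In Section \ref{ScModel} we produce the product structure $X\times Y$, using a symplectic filling which is constructed in the appendix. The fiber Hamiltonians are chosen in Section \ref{ScFiber}. Mechanism (1) is treated in Section \ref{ScHom}. Section \ref{ScLimit} completes the proof and lists open questions.

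Several ideas are borrowed. The combinatorics of Section \ref{ScSlow} is modeled on Vershik's nonstandard filtrations \cite{Ver}, specifically on Tsirelson's example (see \cite{CL}), and the use of separated time scales goes back to \cite{Fel76}. The maps in Lemma \ref{LmEuclid} are the symmetric probes of \cite{Bre}, which realize Chekanov's isotopies of product tori \cite{Che96}. Section \ref{ScHom} uses scattering maps \cite{DLS}. Passing to a limit of nonergodic systems follows \cite{AK, Kat73} and, in the partially hyperbolic setting, \cite{HPT}.

\section{Reeb flows and the Bernoulli property}
\label{ScResults}
A Reeb flow $F^t$ on a closed manifold is always considered with the normalized contact volume. For geodesic flows and for starshaped energy surfaces this is the Liouville measure. We call the flow K, Bernoulli, or loosely Bernoulli if $F^1$ has that property.

\begin{definition}
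A contact form $\beta_*$ on $M$ is {\em Zoll} if its Reeb flow generates a free circle action. A {\em reverser} of $\beta_*$ is a smooth involution $\sigma$ of $M$ without fixed points such that $\sigma^*\beta_*=-\beta_*$.
\end{definition}

Two ergodic automorphisms are {\em Kakutani equivalent} if they have isomorphic induced maps. As in \cite{DDKN1}, a map $F$ is {\em mixing with rate $\psi$ on $C^r$} if the covariance of $H_1$ and $H_2\circ F^n$ is ${\rm O}(\psi(n)\|H_1\|_{C^r}\|H_2\|_{C^r})$.

\begin{theorem}\label{ThMain}
Let $\beta_*$ be a Zoll form on a closed connected manifold $M$ of dimension $2d-1$, $d\ge8$. Let $T$ be an ergodic automorphism of a Lebesgue space, and let $\psi(n)$ be a positive sequence tending to $0$. Then there is a function $\kappa$, arbitrarily $C^\infty$ close to $1$, such that the Reeb flow $F^t$ of $\kappa\beta_*$ has the following properties.

(a) $F^1$ is K.

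(b) $F^1$ is not a factor of any automorphism which is Kakutani equivalent to $T$.

(c) $F^1$ is not mixing with rate $\psi$ on $C^r$ for any $r$.

If $\beta_*$ has a reverser $\sigma$, then we can take $\kappa\circ\sigma=\kappa$.
\end{theorem}

\begin{corollary}\label{CrMain}
Let $d\ge 8$. There are K flows which are not loosely Bernoulli, and hence not Bernoulli, among

(a) geodesic flows of reversible Finsler metrics in any $C^\infty$ neighborhood of the round metric on $S^d$;

(b) Hamiltonian flows on strictly convex energy surfaces in any $C^\infty$ neighborhood of the round sphere in $\reals^{2d}$.

In each such neighborhood their time one maps represent uncountably many Kakutani classes.
\end{corollary}

\begin{proof}
The unit cotangent bundle of $S^d$ is Zoll, with the reverser $z\mapsto -z$. The form $\kappa\beta_*$ is induced by the Liouville form on the hypersurface $\{\kappa(z)z\}$. This hypersurface is symmetric and fiberwise strictly convex, so it is the unit cotangent bundle of a reversible Finsler metric. For (b) take the hypersurface $\{\sqrt{\kappa(z)}\,z: z\in S^{2d-1}\}$ and the Hamiltonian homogeneous of degree two which equals $1$ on it.

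Let $T$ be the full two-shift with its uniform measure. Every loosely Bernoulli automorphism of finite positive entropy is Kakutani equivalent to $T$ (\cite{ORW}), so the first claim follows from Theorem \ref{ThMain}.

Suppose that the K examples in some neighborhood fall into countably many classes, with representatives $F_1,F_2,\dots$ Apply the theorem to the ergodic automorphism $T=\prod_i F_i$. The resulting map $F^1$ is obtained from some $F_i$ by inducing and building a tower. The same operations applied to $T$ give an extension of $F^1$, contradicting Theorem \ref{ThMain}(b).
\end{proof}

We write the proof of Theorem \ref{ThMain} in the presence of a reverser, and call the image of an object under $\sigma$ its {\em mirror}. If there is no reverser, all references to mirrors should be omitted.

\section{Background}
\label{ScBack}
We use the pointwise definitions of partial hyperbolicity and center bunching from \cite{BW}. Both conditions are $C^1$ open. The strong stable and unstable foliations are absolutely continuous. Their local leaves, and the conditional densities of volume on them, depend continuously on the point and on the map in the $C^2$ topology (see \cite{BP}; the densities are uniformly convergent products of ratios of Jacobians). A set is {\em bi-essentially saturated} if it coincides mod $0$ with a union of stable leaves, and also with a union of unstable leaves.

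\begin{theorem}\label{ThBW} (\cite[Theorem 5.1]{BW})
For a $C^2$ partially hyperbolic center bunched diffeomorphism of a closed manifold, the set of Lebesgue density points of a bi-essentially saturated set is saturated by stable leaves and by unstable leaves.
\end{theorem}

\begin{theorem}\label{ThEuclid} (see \cite{MN})
The map of $(0,\infty)^2$ which subtracts the smaller coordinate from the larger one is ergodic for the Lebesgue measure.
\end{theorem}

For two words of length $N$ let $\bar f_N=1-l/N$, where $l$ is the length of their longest common subsequence. For two stationary processes let $\bar f_N$ be the minimal expectation of this quantity over all couplings of their words of length $N$, and let $\bar f=\limsup_N\bar f_N$.

\begin{lemma}\label{LmSep}
Given an ergodic $T$ and a finite alphabet, there is a countable family of ergodic processes whose $\bar f$ closure contains every process in this alphabet which is a factor of an automorphism Kakutani equivalent to $T$.
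\end{lemma}

\begin{proof}
Such a process is obtained by concatenating the words $w(T^i\omega)$, where $w$ is a measurable function with values in finite, possibly empty, words and $0<\int|w|<\infty$. Indeed, on the set where the induced maps are identified let $w$ be the name read until the first return, and let $w$ be empty elsewhere. Conversely, every such $w$ defines an ergodic process.

Consider the countably many finite valued functions $w'$ whose level sets belong to a fixed countable dense algebra. We can make $\int_{w\ne w'}(|w|+|w'|)$ arbitrarily small. The two stationary processes can then be started, with probability close to $1$, from the same $\omega$ and the same position in its word. By the ergodic theorem they agree after deleting a set of symbols of small density.
\end{proof}

Let $\mu_0$ be a smooth probability measure on a closed manifold $M$, and let $P$ be a conditional expectation on $L^2(\mu_0)$. Define a measure $m_P$ on $M\times M$ by $\int H(z)H'(z')\,dm_P=\langle PH,H'\rangle$. For a diffeomorphism $F$ put
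$$c_\pm(P,F)=\sum_{n\ge0}\int {\rm dist}(F^{\pm n}z,F^{\pm n}z')\,dm_P(z,z').$$

\begin{lemma}\label{LmPinsker}
Suppose that $F$ preserves a probability measure equivalent to $\mu_0$. If $c_+(P,F)$ or $c_-(P,F)$ is finite, then $P1_A=1_A$ for each set $A$ in the Pinsker $\sigma$-algebra of $F$.
\end{lemma}

\begin{proof}
Say $c_+<\infty$. Let $H$ be Lipschitz. Integrating in $t$ we see that, for almost every $t$, the probabilities that $t$ separates $H(F^nz)$ from $H(F^nz')$ are summable in $n$. Using such sets $\{H>t\}$ we build an increasing sequence of finite partitions which separates points. By the Borel--Cantelli lemma, for each of these partitions the forward names of $m_P$-almost every pair eventually agree. So $1_A(z)=1_A(z')$ almost surely for each set $A$ in its forward tail, which means that $P1_A=1_A$. The union of these tails is dense in the Pinsker $\sigma$-algebra (\cite{RS}).
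\end{proof}

Throughout the paper $\Sigma$ is a closed orientable hyperbolic surface and $X$ is its unit cotangent bundle. We denote by $\alpha$ the contact form on $X$, by $R$ its Reeb field and by $f^t$ the geodesic flow. On a symplectic manifold $(Y,d\lambda)$ we define the Hamiltonian field $Z_K$ by $\iota_{Z_K}d\lambda=-dK$.

\begin{lemma}\label{LmReeb}
Let $G>0$ be a function on $X\times Y$ and $\beta=G\alpha+\lambda$. The kernel of $d\beta$ is spanned by
\begin{equation}\label{EqV}
R+W-Z_{G(x,\cdot)},
\end{equation}
where $W\in\ker\alpha\subset TX$ vanishes wherever $d_xG$ vanishes on $\ker\alpha$. The value of $\beta$ on this field is $G-\lambda(Z_{G(x,\cdot)})$.
\end{lemma}

\begin{proof}
Define $W$ by $G\,\iota_Wd\alpha=d_xG$ on $\ker\alpha$. Then $dG$ takes the value $dG(R)$ on \eqref{EqV}. Contracting $d\beta=dG\wedge\alpha+G\,d\alpha+d\lambda$ with \eqref{EqV} gives $dG(R)\alpha-d_xG+G\,\iota_Wd\alpha=0$. Finally, $d\beta$ is nondegenerate on $\ker\alpha\oplus TY$.
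\end{proof}

\section{Slow observables and Kakutani equivalence}
\label{ScSlow}
Let $q_0=2^{10}$, $q_{k+1}=q_k^2$ and $\eps_k=20/q_k$, so that $\bar\eps:=\sum_k\eps_k<1/50$. Let $\cA_k$ be the affine plane over the field with $q_k$ elements. There are $q_k^4=|\cA_{k+1}|$ polynomials of degree at most $3$ over this field, and we identify $\cA_{k+1}$ with the set of their graphs. Thus each $b\in\cA_{k+1}$ is a subset of $\cA_k$ with $q_k$ elements, and
\begin{equation}\label{EqThree}
|b\cap b'|\le3\quad\text{for } b\ne b'.
\end{equation}
The values of a random polynomial are uniform and pairwise independent. Hence if $|H|\le1$ on $\cA_k$ and $b$ is uniformly distributed, then
\begin{equation}\label{EqVar}
{\rm Var}\Big(\frac1{q_k}\sum_{a\in b}H(a)\Big)\le\frac1{q_k}.
\end{equation}

Apply Lemma \ref{LmSep} to $T$ and the alphabet $\cA_0$. List the resulting processes as $\zeta_0,\zeta_1,\dots$, each of them appearing infinitely often. Given positive integers $n_0,\dots,n_k$, choose an integer $L_k\ge(n_0+\dots+n_k)/\eps_k$. Then choose a multiple $N_k$ of $L_k$ with the following property. If two independent words of $\zeta_k$ of length $N_k$ are cut into consecutive blocks of length $L_k$, then blocks of the first word can be paired with equal blocks of the second so that the expected proportion of unpaired blocks is at most $\eps_k$. This is possible by the ergodic theorem, provided that the blocks have the same limiting frequencies in the two words. To ensure that, we may first shift the grid in the second word by less than $L_k$, since the shift permutes cyclically the ergodic components of its $L_k$-th power. We allow such a shift and count the leftover symbols as unpaired. Note that $N_k$ depends only on $T$ and $n_0,\dots,n_k$.

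Let $F$ be an automorphism of $(M,\mu)$ and let $a_k:M\to\cA_k$ be measurable. We consider the following hypotheses, for all $k\ge0$.
\begin{itemize}
\item[(A1)] $\mu(a_k\notin a_{k+1})\le\eps_k$;
\item[(A2)] $\displaystyle\int\max_{a\in\cA_k}\frac{1}{n_k}\,\#\{0\le i<n_k: a_k(F^iz)=a\}\,d\mu(z)\le\eps_k$;
\item[(A3)] $\mu(a_{k+1}\circ F\ne a_{k+1})\le\eps_k/N_k$;
\item[(A4)] $\mu(a_{k+1}=b)\le\eps_k$ for each $b\in\cA_{k+1}$.
\end{itemize}

\begin{proposition}\label{PrSlow}
If (A1)--(A4) hold, then $F$ is not a factor of any automorphism which is Kakutani equivalent to $T$.
\end{proposition}

\begin{proof}
Otherwise there is $k$ such that the $\bar f_{N_k}$ distance between $\zeta_k$ and the process $(a_0\circ F^i)$ is less than $1/5$. Write $N=N_k$ and $L=L_k$. Take two independent copies of a corresponding coupling, and let $z,z'\in M$ be the two independent points so obtained. Compose the matching of $z$ with its $\zeta_k$-word, the pairing of blocks, and the matching of the second $\zeta_k$-word with $z'$. We get a partial bijection $\cM\subset[0,N)^2$ such that $a_0(F^iz)=a_0(F^jz')$ for $(i,j)\in\cM$ and
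\begin{equation}\label{EqLower}
\EXP|\cM|\ge(3/5-\bar\eps)N.
\end{equation}
It consists of at most $N/L$ increasing pieces, and different pieces occupy disjoint intervals in each coordinate.

Consider the first level, if there is one up to $k+1$, at which the labels of $F^iz$ and $F^jz'$ differ. We see that each $(i,j)\in\cM$ is of one of three types:

(i) $a_{k+1}(F^iz)=a_{k+1}(F^jz')$;

(ii) for some $l\le k$, $a_l\notin a_{l+1}$ at $F^iz$ or at $F^jz'$;

(iii) for some $l\le k$, the sets $b=a_{l+1}(F^iz)$ and $b'=a_{l+1}(F^jz')$ are different and $a_l(F^iz)\in b\cap b'$.

By (A3) and (A4), with probability at least $1-3\eps_k$ the function $a_{k+1}$ takes two different constant values on the two orbit segments. So type (i) contributes at most $3\bar\eps N$ to $\EXP|\cM|$. By (A1), type (ii) contributes at most $2\bar\eps N$.

For type (iii) fix $l$ and cover the range of $i$ by consecutive intervals of length $n_l$. Call an interval exceptional if $(b,b')$ is not constant on the pairs of $\cM$ above it. At most $N/L$ intervals meet two pieces of $\cM$. Each other exceptional interval accounts for its own change of $a_{l+1}$ along one of the two orbits. By (A3) the expected number of such changes is at most $2N\eps_l/N_l\le 2N\eps_l/n_l$. On a nonexceptional interval, \eqref{EqThree} leaves at most three values for $a_l(F^iz)$, and (A2) applies. So level $l$ contributes at most
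$$n_lN/L+2\eps_lN+3\eps_l(N+n_l)\le n_lN/L+8\eps_lN.$$
Summing, we get $\EXP|\cM|\le14\bar\eps N$. This contradicts \eqref{EqLower}.
\end{proof}

\section{Integrable fibers with ergodic monodromy}
\label{ScModel}
\subsection{Results}
The first perturbation of $\beta_*$ creates the hyperbolic base and the scenery. We call a foliation {\em ergodic} if every measurable union of leaves is null or conull.

\begin{proposition}\label{PrModel}
There are a contact form $\beta_0$ arbitrarily $C^\infty$ close to $\beta_*$ and an open set $X\times Y\subset M$ of full measure on which $\beta_0=E\alpha+\lambda$, with the following properties.

(a) There is a torus bundle $\pi:Y\to B$, $\dim B=d-2$, with local action-angle coordinates $(I,\theta)$ in which $\lambda=I\cdot d\theta$. The function $E>0$ depends only on $I$, and the Reeb flow of $\beta_0$ is
\begin{equation}\label{EqF0}
F_0^t(x,I,\theta)=(f^{tv(I)}x,\;I,\;\theta+tw(I)),\qquad v>0.
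\end{equation}

(b) $B$ carries an ergodic foliation of codimension two. Locally its leaves are the level sets of a pair $p=(p_1,p_2)$ of action variables, and on overlaps these pairs differ by elements of $\GL_2(\integers)$.

(c) $\sigma^*\beta_0=-\beta_0$ and $\sigma(x,y)=(-x,\sigma y)$. The involution of $Y$ covers an involution of $B$ which preserves the foliation and has no fixed points.
\end{proposition}

\subsection{The Euclidean algorithm}
Let $m=d-5\ge3$. On $\complex^m$ we use the primitive ${\rm Im}(\bar u\cdot du)=\sum I_jd\theta_j$, where $u_j=\sqrt{I_j}e^{i\theta_j}$. Put
$$p=(I_1-I_3,\;I_2-I_3),\qquad \mathbb B=\{|u|^2<r\}.$$

\begin{lemma}\label{LmEuclid}
There are compactly supported symplectomorphisms $S_1,S_2,\dots$ of $\mathbb B$ and open sets $O_i\subset\mathbb B\cap(\complex^*)^m$, invariant under $S_i$ and under the standard torus action, such that

(a) on $O_i$ the map $S_i$ is linear in $(I,\theta)$, preserves $I\cdot d\theta$, and satisfies $p\circ S_i=A_ip$ with $A_i\in\GL_2(\integers)$;

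(b) a measurable subset of $p(\mathbb B)$ which is invariant under all the maps $A_i|_{p(O_i)}$ is null or conull.
\end{lemma}

\begin{proof}
For $1\le j<l\le3$ the time $\pi$ map of the Hamiltonian $\frac12|u_j-u_l|^2$ exchanges $u_j$ and $u_l$. This Hamiltonian commutes with $|u|^2$. Multiplying it by a cutoff function of $|u|^2$, we get a compactly supported map which performs the exchange on any prescribed smaller ball.

Next, on $\{u_2\ne0\}$ put $u_1'=u_1e^{i\theta_2}$ and $c=I_2-I_1$. Then $(u_1',c,\theta_2,u_3,\dots,u_m)$ are canonical coordinates. The Hamiltonian $\frac12|u_1'-u_3|^2$ commutes with $c$, with $s=I_1+I_3$ and with $I_4,\dots,I_m$. Multiply it by a cutoff function of these quantities, compactly supported in the region
$$c>0,\qquad 2s+c+I_4+\dots+I_m<r.$$
The product is smooth and compactly supported in $\mathbb B$. Where the cutoff is locally equal to $1$, its time $\pi$ map exchanges $u_1'$ and $u_3$. So it is linear in $(I,\theta)$ and acts by
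\begin{equation}\label{EqProbe}
(I_1,I_2,I_3)\mapsto(I_3,\;I_2-I_1+I_3,\;I_1).
\end{equation}
For each of the four Hamiltonians take a sequence of cutoffs exhausting the allowed region. Let $O_i$ be the part of $(\complex^*)^m$ where the cutoff is locally $1$. The four linear involutions fix $(1,1,1)$, which gives (a).

The exchanges bring almost every $p$ to the triangle $\{p_1,p_2>0,\ p_1+p_2<r\}$, and one of them acts there by $(p_1,p_2)\mapsto(p_2,p_1)$. Suppose that $p$ is in the triangle and $p_2>p_1$. Then \eqref{EqProbe} is available, since we can take $I_3,\dots,I_m$ small. Followed by the exchange of $u_1$ and $u_3$, it gives $(p_1,p_2)\mapsto(p_1,p_2-p_1)$. Almost every orbit of the Euclidean algorithm enters the triangle and stays there. So an invariant subset of the triangle extends to an invariant subset of the quadrant, and (b) follows from Theorem \ref{ThEuclid}.
\end{proof}

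\subsection{Proof of Proposition \ref{PrModel}}
Let $Q=M/S^1$ be the closed connected symplectic manifold of Reeb orbits of $\beta_*$. Consider the manifold of the same dimension
$$V=T^*\Sigma\times T^*\Tor^2\times\complex^m,\qquad\lambda_V=\lambda_\Sigma+J\cdot d\varphi+{\rm Im}(\bar u\cdot du),$$
with coordinates $(\xi,J,\varphi,u)$, where $\lambda_\Sigma$ is the Liouville form.

\begin{definition}\label{DfRibbon}
Let $\cJ$ be a connected surface immersed in the $J$-plane, made of countably many open rectangles joined by strips. Each rectangle has finitely many strips, attached away from its corners. Let $r:\cJ\to(0,\infty)$ be constant on each rectangle, and equal on each strip (including its two ends) to a constant smaller than those of the adjacent rectangles. A {\em ribbon domain} is the set
$$U=\{(\xi,J,\varphi,u): J\in\cJ,\ |\xi|<r(J),\ |u|^2<r(J)\}.$$
\end{definition}

By Proposition \ref{PrFill}, an open subset of $Q$ of full measure is a ribbon domain $U$. Over $U$ the form $\beta_*-\lambda_V$ is a flat connection with trivial holonomy along $\Sigma$. So the circle bundle and its connection are pulled back from the space $C_0$ of the variables $(J,\varphi,u)$.

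\medskip\noindent{\bf Step 1: the tori.} In each rectangle choose disjoint closed discs $D_1,D_2,\dots$ which accumulate only at a corner. Apply Lemma \ref{LmEuclid} with the value of $r$ on this rectangle, and choose $r_i<r$ so that $S_i$ is supported in $\{|u|^2< r_i\}$. Let $S$ act on $u$ by $S_i$ when $J$ is in the interior of $D_i$, and let $S$ be the identity elsewhere. On mirror rectangles use mirror data. Then $S$ is a symplectomorphism of the complement in $C_0$ of the slits
$$\{J\in\partial D_i,\ |u|^2\le r_i\}.$$
Consider the preimages under $S$ of the standard tori on which $J$ and all $I_j>0$ are constant. By Lemma \ref{LmEuclid}(a), this family of tori and the form $S^*(J\cdot d\varphi+I\cdot d\theta)$ extend smoothly across the windows $\{J\in\partial D_i,\ u\in O_i\}$. We obtain an open set $C\subset C_0$ of full measure, a torus bundle $C\to B_0$, and a primitive $\lambda_C$ of the symplectic form which is locally of the action-angle type. The pairs $p\circ S$ define a foliation of $B_0$ with transition maps in $\GL_2(\integers)$.

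\medskip\noindent{\bf Step 2: ergodicity.} Over one rectangle, each level set of $p\circ S$ is connected even without the windows. Indeed, starting over $D_i$ we can increase $(I_1,I_2,I_3)$ in the direction $(1,1,1)$ until $\sum I_j>r_i$, and then leave $D_i$. Over the complement of the discs the level set is a product of connected sets. So over this rectangle a union of leaves is the preimage of a subset of $p(\mathbb B)$. The windows force this subset to be invariant under the maps $A_i|_{p(O_i)}$. By Lemma \ref{LmEuclid}(b) it is null or conull. All leaves over a strip continue into both adjacent rectangles, and $\cJ$ is connected. Hence the foliation is ergodic.

\medskip\noindent{\bf Step 3: the contact form.} Let $E=|\xi|$, so that $\lambda_\Sigma=E\alpha$ for $E>0$. Let
$$B=\{(b,E): b\in B_0,\ 0<E<r(b)\},$$
with the foliation pulled back from $B_0$. The part of $M$ over $B$ is $X\times Y$, where $Y$ is a torus bundle over $B$ whose fibers include the Reeb circles. The form $\vartheta=\beta_*-\lambda_\Sigma-\lambda_C$ is closed. Locally $\vartheta=dt$, where $t$ is an angle on these circles.

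Let $h=\sum_i\delta_i\chi_i(b)\rho_i(E^2)$. Here the smooth function $\rho_i(E^2)$ has negative derivative for $0<E<e_i$ and vanishes for $E\ge e_i$, and $\chi_i\ge0$. We choose these data so that the sets ${\rm supp}\,\chi_i\times[0,e_i]$ are compact in $\{0\le E<r(b)\}$, while the sets $\{\chi_i>0\}\times(0,e_i)$ cover $B$. We include each term together with its mirror. If $\delta_i>0$ are small enough, then $h\vartheta$ extends by zero to a $C^\infty$ small form on $M$. Put
$$\beta_0=\beta_*+h\vartheta=E\alpha+\lambda,\qquad\lambda=(1+h)\,dt+\lambda_C.$$
Since $\partial_Eh<0$ on $B$, the function $1+h$ and the actions $I'$ of $\lambda_C$ form local coordinates $I$ on $B$. So $\lambda$ has the form required in (a). Lemma \ref{LmReeb} gives \eqref{EqF0} with
$$\frac1v=E-I\cdot\partial_IE=\frac{1+h-E\,\partial_Eh-I'\cdot\partial_{I'}h}{|\partial_Eh|},$$
which is positive if the $\delta_i$ are small. Property (b) follows from Step 2. Property (c) follows from Proposition \ref{PrFill} and the symmetry of our choices. \qed

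\section{Hamiltonians in the fiber}
\label{ScFiber}
\subsection{Results}
Let $\mu_0$ be the normalized contact volume of $\beta_0$ and let $\nu$ be its projection to $B$. We regard functions and $\sigma$-algebras on $B$ also as objects on $Y$ and on $M$.

\begin{proposition}\label{PrFiber}
There are finite $\sigma$-invariant sets $\emptyset=\cK_0\subset\cK_1\subset\dots\subset C_c^\infty(Y)$ with the following property. Let $\cI_k$ be the $\sigma$-algebra of those $A\subset B$ for which $\pi^{-1}A$ is invariant mod $0$ under the flows of $Z_K$, $K\in\cK_k$. Then $\bigcap_k\cI_k$ is trivial, and there are uniformly distributed $\cI_k$-measurable functions $a_k:B\to\cA_k$ such that
\begin{equation}\label{EqLabels}
\nu(a_k\notin a_{k+1})\le\frac1{q_k},\qquad\int\max_{a\in\cA_k}\nu(a_k=a\,|\,\cI_{k+1})\,d\nu\le\frac2{q_k}.
\end{equation}
\end{proposition}

\subsection{Nested boxes}
\begin{definition}
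A {\em box} is an embedded copy of $\Pi\times\mathbb D$ in $B$, where $\Pi\subset\reals^2$ is a finite union of closed squares, $\mathbb D$ is a closed ball of dimension $d-4$, and each {\em plaque} $\{{\rm pt}\}\times\mathbb D$ lies in a leaf. A finite family $\cP$ of boxes is {\em nested} if $\sigma$ permutes its boxes, moving each off itself, and any two plaques are equal, or disjoint, or one lies in the interior of the other. Maximal plaques are called {\em cells}. We denote by $|\cP|$ the union of the boxes, and by $\cI(\cP)$ the $\sigma$-algebra of sets which split no cell.
\end{definition}

In each leaf the cells form a locally finite family of disjoint smooth closed balls. In particular their complement in the leaf is connected.

\begin{lemma}\label{LmBoxHam}
To each box one can assign finitely many functions in $C_c^\infty(Y)$, compatibly with $\sigma$, so that for every nested $\cP$ the following holds. A set $A\subset B$ belongs to $\cI(\cP)$ mod $0$ if and only if $\pi^{-1}A$ is invariant mod $0$ under the Hamiltonian flows of all functions assigned to the boxes of $\cP$.
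\end{lemma}

\begin{proof}
The pairs $p$ generate local free actions of $\Tor^2$ on $Y$ whose orbits are globally defined. Embed the manifold of these orbits in a Euclidean space, with coordinate functions $k_1,\dots,k_l$, and put $k_0=1$. Take a smooth function $\rho\ge0$ on $B$ which is positive exactly on the interior of the box. Assign to the box the functions $\rho k_0,\dots,\rho k_l$.

Over the interior of the box their differentials span the annihilator of the $\Tor^2$-orbits, so their Hamiltonian fields span $\ker dp$. Elsewhere the fields vanish. Thus the flows preserve the preimage of each plaque. Conversely, an invariant function has zero distributional derivative along the plaques, so it is almost everywhere constant on almost every plaque.
\end{proof}

The next lemma says that cells can be merged in a practically arbitrary way.

\begin{lemma}\label{LmMerge}
Let $\cP$ be nested and let $\cW$ be a finite partition of $B$ into $\sigma$-invariant sets from $\cI(\cP)$. For any bounded measurable $H_1,\dots,H_l$ and $\eps>0$ there is a nested $\cP'\supset\cP$ such that
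$$\|\EXP_\nu(H_i\,|\,\cI(\cP'))-\EXP_\nu(H_i\,|\,\cW)\|_{L^2}<\eps,\qquad i=1,\dots,l.$$
\end{lemma}

\begin{proof}
Sets of sufficiently small measure can be neglected. Use the Vitali and Lebesgue theorems to add small disjoint boxes outside $|\cP|$, each lying mostly in one element of $\cW$, and change $\cW$ slightly so that it does not split them. In this way we may assume that $\nu(B\setminus|\cP|)$ is as small as we wish.

\medskip\noindent{\bf Step 1: groups of cells.} The transverse measure $dp_1dp_2$ is holonomy invariant. It induces a finite measure $\eta$ on the set of cells, and the restriction of $\nu$ to $|\cP|$ equals $\int\nu_C\,d\eta(C)$, with $\nu_C$ supported on the cell $C$. By ergodicity, any two sets of cells of equal measure can be matched mod $0$ by a measure preserving Borel bijection which keeps each cell in its leaf.

Fix an element of $\cW$, and put $\mathbf m(C)=(\nu_C(1),\nu_C(H_1),\dots,\nu_C(H_l))$. Take a Borel set of cells in this element which contains exactly one cell from each pair $\{C,\sigma C\}$. Up to a small remainder, divide it into finitely many sets of equal measure on which $\mathbf m$ and $\mathbf m\circ\sigma$ are almost constant. Cut each set into two halves of equal measure and replace the second half by its mirror. Then match all the resulting sets with one another.

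Together with the mirror matching, this distributes most cells of our element into finite groups. Each group lies in one leaf and is disjoint from its mirror. The sum of $\mathbf m$ over a group is, up to a common factor, a Riemann sum for the integral of $\mathbf m$ over all cells of the element. So the $\nu$-average of $H_i$ over each group is close to its average over the element. We do this for all elements of $\cW$.

\medskip\noindent{\bf Step 2: trees.} Fix a complete $\sigma$-invariant metric on $B$, and measure distances inside the leaves. Order each group, and join its consecutive cells by paths in the leaf which meet cells only at their endpoints, transversally. Use mirror paths for mirror groups. Here and below the objects are subject to open conditions. They can therefore be taken from countable lists of smooth families, which makes the choices Borel.

Discard the groups which use very long paths. The remaining paths form a locally finite family in each leaf. Hence the pairs consisting of a path and its mirror can be divided into countably many Borel classes, so that different pairs of one class are at distance more than $1$. The leaves have dimension at least $4$. Treating the classes one after another, we perturb each path by less than $1/4$ into an embedded arc which misses its own mirror and the finitely many nearby arcs treated before. Now each group, together with its arcs, is a tree of balls. These trees and the remaining cells are pairwise disjoint and locally finite.

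\medskip\noindent{\bf Step 3: new boxes.} Each tree has arbitrarily small neighborhoods in its leaf which are smooth closed balls. A ball in a leaf has a product neighborhood, so we can take these balls to be plaques of boxes from a fixed countable list. Choose them symmetrically, and so close to the trees that they are pairwise disjoint and meet no other cells.

After discarding a set of small measure, only finitely many boxes from the list are used, and the parameters of the chosen plaques form compact sets $\Pi_j^0$. The compact sets $\Pi_j^0\times\mathbb D$ and their mirrors are pairwise disjoint, and the sets $\Pi_j^0\times\partial\mathbb D$ miss $|\cP|$. Both properties persist when $\Pi_j^0$ is replaced by a small neighborhood $\Pi_j$ which is a finite union of squares. The added plaques have arbitrarily small total measure. Let $\cP'$ consist of $\cP$, the boxes $\Pi_j\times\mathbb D$ and their mirrors. An old plaque is connected and misses the boundary of each new plaque, so $\cP'$ is nested.

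Outside a set of small measure, each cell of $\cP'$ consists of one group and of some points of $B\setminus|\cP|$. The latter set has small measure, so the lemma follows from Step 1.
\end{proof}

\subsection{Proof of Proposition \ref{PrFiber}}
Fix functions $H_1,H_2,\dots$ with $|H_i|\le1$ whose span is dense in $L^2(\nu)$. We construct increasing nested families $\cP_k$, and $\sigma$-invariant uniformly distributed functions $a_k$ which are measurable for $\cI_k=\cI(\cP_k)$. Lemma \ref{LmBoxHam} then provides $\cK_k$. Start with $\cP_0=\emptyset$ and any such $a_0$.

Suppose that $\cP_k$ and $a_k$ are given. The $\sigma$-invariant sets of $\cI_k$ form a nonatomic $\sigma$-algebra. By Lyapunov's convexity theorem we can split each set $\{a_k=a\}$ into $q_k^3$ such sets, having equal measures and equal integrals of $H_1,\dots,H_k$. Label them by the $q_k^3$ elements $b\in\cA_{k+1}$ containing $a$. This defines a uniformly distributed function $\tilde a:B\to\cA_{k+1}$ with $a_k\in\tilde a$ and $\nu(a_k=a\,|\,\tilde a)\le1/q_k$. Moreover, $\EXP(H_i\,|\,\tilde a=b)$ is the average of $\EXP(H_i\,|\,a_k=a)$ over $a\in b$. So by \eqref{EqVar}
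$$\|\EXP(H_i\,|\,\tilde a)-\nu(H_i)\|_{L^2}\le q_k^{-1/2},\qquad i\le k.$$

Apply Lemma \ref{LmMerge}, with very small $\eps$, to the partition defined by $\tilde a$. As test functions take $H_1,\dots,H_k$ and the indicators of the level sets of $a_k$ and of $\tilde a$. Call the result $\cP_{k+1}$. We obtain the second inequality in \eqref{EqLabels} and
\begin{equation}\label{EqTail}
\|\EXP(H_i\,|\,\cI_{k+1})-\nu(H_i)\|_{L^2}\le2q_k^{-1/2},\qquad i\le k.
\end{equation}
The level sets of $\tilde a$ are nearly $\cI_{k+1}$-measurable. Replace $\tilde a$ on each new cell by its most frequent value, and then restore the uniform distribution by a change on a small set from $\cI_{k+1}$, all symmetrically. This gives $a_{k+1}$ satisfying the first inequality in \eqref{EqLabels}. Finally, \eqref{EqTail} shows that $\bigcap_k\cI_k$ is trivial. \qed

\section{Homoclinic orbits and ergodic components}
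\label{ScHom}
\subsection{Perturbations}
The union of a closed orbit of $f^t$ and an orbit homoclinic to it is disjoint from its image under $x\mapsto-x$. By the Smale--Birkhoff theorem, there is a compact invariant set with the same property on which $f^t$ is a suspension of the full two-shift. Let $\gamma$ be its orbit coded by $0^\infty$, and let $\gamma_j$ be the homoclinic orbit coded by $0^\infty1^j0^\infty$, $j\ge1$.

The word $01^j0$ occurs once in the code of $\gamma_j$ and does not occur in the other codes. So there are a neighborhood $X_0$ of $\gamma$ and small flow boxes $X_j$ with the following properties. The box $X_j$ meets $\gamma_j$ in a single arc $\gamma_j((-\delta_j,\delta_j))$, and it misses $X_0$ and all $\gamma_i$ with $i\ne j$. Its mirror misses $X_0$ and all $\gamma_i$.

On $X_j$ choose a function $s$ with $s(\gamma_j(t))=t$ and a function $\chi_j\in C_c^\infty(X_j)$ with $\int\chi_j(\gamma_j(t))\,dt=1$, so that $ds$ and $d\chi_j$ vanish on $\ker\alpha$ along $\gamma_j$. Let $\phi^s$ be the flow of $-Z_E$. It acts by $\theta\mapsto\theta+sw/v$. For $K\in C_c^\infty(Y)$, the {\em insertion of $K$ along $\gamma_j$} is the sum of the function
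$$-\chi_j(x)\,K(\phi^{-s(x)}y)$$
and its mirror. We consider functions $G$ obtained from $E$ by adding finitely many insertions along distinct orbits $\gamma_j$. The form $\beta_G=G\alpha+\lambda$ equals $\beta_0$ outside a compact subset of $X\times Y$, so it is a smooth form on $M$. When it is a contact form, we denote by $F_G^t$ its Reeb flow and by $\mu_G$ its normalized volume.

The speed $v$ degenerates at infinity in $B$. In order to use Theorem \ref{ThBW} we pass to closed manifolds. Fix a smooth proper function $\varrho:B\to[0,\infty)$. Let $c$ be a regular value such that $G-E$ is supported in $\{\varrho<c\}$, and form the double
$$Y_c=\{(y,y')\in Y\times\reals:\varrho(\pi y)+y'^2=c\}.$$
Near $\varrho=c$ the flow is given by \eqref{EqF0}, so it lifts to a smooth flow on the closed manifold $X\times Y_c$. Fix a forward invariant local weak stable manifold $W_\gamma\subset X_0$ of $\gamma$.

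\begin{definition}
$G$ is {\em admissible} if $G>0$, $\beta_G$ is a contact form, and on $X\times Y_c$

(a) some power of $F_G^1$ is partially hyperbolic and center bunched, with one dimensional stable and unstable bundles;

(b) every unstable leaf has a transverse intersection with $W_\gamma\times Y_c$.
\end{definition}

\begin{lemma}\label{LmAdm}
Admissibility does not depend on $c$. The function $E$ is admissible. An admissible function remains so after adding insertions which are supported in a given compact set and are sufficiently small.
\end{lemma}

\begin{proof}
Over a compact subset of $B$, the flow \eqref{EqF0} contracts and expands the strong stable and unstable bundles of $f^t$ exponentially. On the invariant complement $\reals R\oplus TY_c$ its derivative grows at most linearly in both directions of time. This gives (a) for $E$. Condition (b) holds for $E$ since the strong unstable leaves of $f^t$ are dense.

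For a general $G$, the double is the union of a compact invariant part which does not depend on $c$ and a compact invariant part where \eqref{EqF0} holds. These can be taken to overlap. The splittings agree on the overlap, since a dominated splitting with given dimensions is unique. So (a) and (b) do not depend on $c$. On a fixed double both conditions are open, (b) by compactness and continuity of unstable leaves.
\end{proof}

\subsection{Scattering}
Let $G$ be admissible, and suppose that it contains the insertion of $K$ along $\gamma_j$. Write $\delta=\delta_j$. By Lemma \ref{LmReeb}, $\gamma_j\times Y$ is invariant. Parametrize an orbit in it by $s$ and write it as $(\gamma_j(s),\phi^sy(s))$. Then \eqref{EqV} becomes $dy/ds=\chi_j(\gamma_j(s))Z_K(y)$. So there is a smooth function $\tau$ such that
$$F_G^{\tau(y)}(\gamma_j(-\delta),\phi^{-\delta}y)=(\gamma_j(\delta),\phi^\delta\Phi_Ky),$$
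where $\Phi_K$ is the time one map of $Z_K$. Before and after this passage the orbit avoids the support of $G-E$.

Let $\gamma_j(-\delta)$ lie on the strong unstable leaf of $\gamma(s_-)$ for $f^t$, and let $\gamma_j(\delta)$ lie on the strong stable leaf of $\gamma(s_+)$. Since $G=E$ over $X_0$, the local strong leaves of points of $\gamma\times Y$ are those of $F_0$. Hence the point $F_G^t(\gamma_j(-\delta),\phi^{-\delta}y)$ lies on the unstable leaf of $\Omega^-(t,y)$ and on the stable leaf of $\Omega^+(t,y)$, where
\begin{equation}\label{EqScatter}
\Omega^-(t,y)=F_0^t(\gamma(s_-),\phi^{-\delta}y),\qquad\Omega^+(t,y)=F_0^{t-\tau(y)}(\gamma(s_+),\phi^\delta\Phi_Ky).
\end{equation}
Both $\Omega^\pm$ are local diffeomorphisms of $\reals\times Y$ onto $\gamma\times Y$. Their projections to $B$ are $\pi y$ and $\pi\Phi_Ky$.

Suppose now that $K$ is a function on $B$, and put $K^*=K-I\cdot\partial_IK$. By Lemma \ref{LmReeb}, $\tau=2\delta/v-K^*$. So on each torus $\gamma\times\pi^{-1}(I)$ the point $\Omega^+$ is the translate of $\Omega^-$ by the vector
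\begin{equation}\label{EqShift}
(s_+-s_--2\delta+vK^*,\;\;\partial_IK+wK^*).
\end{equation}
We call $K$ {\em generic} on a compact set $B'\subset B$ if this translation is ergodic for almost every $I\in B'$.

There are arbitrarily small generic functions with support in a fixed compact set. Indeed, \eqref{EqShift} is an invertible affine function of the $1$-jet of $K$ at $I$. Take a finite dimensional subspace of $C_c^\infty(B)$ which realizes all $1$-jets at all points of $B'$. By Fubini's theorem, almost every element of it is generic.

\begin{proposition}\label{PrComp}
Let $B_k$ be a compact sublevel set of $\varrho$ whose interior contains the projections of the supports of all $K\in\cK_k$. Let $M_k=X\times\pi^{-1}B_k$. Let $G$ be admissible and suppose that

(i) each inserted function is a multiple of an element of $\cK_k$ or a function on $B$;

(ii) two rationally independent multiples of each $K\in\cK_k$ are inserted;

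(iii) one of the inserted functions on $B$ is generic on $B_k$.

Then all sets in $\cI_k$ are $F_G^t$-invariant mod $0$. For a measurable set $A\subset M_k$ the following are equivalent mod $0$: $A\in\cI_k$; $A$ is $F_G^1$-invariant; $A$ is bi-essentially saturated.
\end{proposition}

\begin{proof}
By (i) and \eqref{EqV}, the $Y$-component of the Reeb field is a combination of fields tangent to the tori and of fields $\phi^s_*Z_K$ with $K\in\cK_k$. All of them annihilate the indicators of sets in $\cI_k$, in the sense of distributions. So these sets are invariant. Invariant sets are bi-essentially saturated by the Hopf argument.

Let $A\subset M_k$ be bi-essentially saturated. Lift it to $X\times Y_c$ with large $c$, and let $\hat A$ be the set of its density points. By Theorem \ref{ThBW}, for each insertion
$$1_{\hat A}\circ\Omega^+=1_{\hat A}\circ\Omega^-.$$
By (iii), $\hat A$ is null or conull on almost every torus $\gamma\times\pi^{-1}(I)$. Thus its trace on $\gamma\times Y$ equals $\gamma\times\pi^{-1}A'$ mod $0$ for some $A'\subset B_k$. By \eqref{EqScatter}, $\pi^{-1}A'$ is invariant mod $0$ under $\Phi_K$ for each inserted $K$. By (ii), for each $K\in\cK_k$ it is invariant under a dense subgroup of the flow of $Z_K$, and hence under the whole flow. So $A'\in\cI_k$.

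It remains to show that $A=X\times\pi^{-1}A'$ mod $0$. The latter set is bi-essentially saturated by the first paragraph. Let $\Delta$ be the symmetric difference between $\hat A$ and the set of its density points. By Theorem \ref{ThBW}, $\Delta$ is saturated by both foliations, and its trace on $\gamma\times Y_c$ is null. The projection $W_\gamma\times Y_c\to\gamma\times Y_c$ along stable leaves is a smooth submersion, so the trace of $\Delta$ on $W_\gamma\times Y_c$ is null. Every unstable leaf crosses this hypersurface transversally. By absolute continuity of the unstable holonomy, $\Delta$ is null.
\end{proof}

\section{The limit flow}
\label{ScLimit}
\subsection{Averaging along leaves}
We do not claim that the limit flow is partially hyperbolic. We transfer Proposition \ref{PrComp} to it by means of Lemma \ref{LmPinsker}.

Let $G$ be admissible. Take a small closed disc of codimension one in $X\times Y$ transverse to the unstable foliation. Consider the unstable arcs of a fixed small length centered on this disc. Let $P$ be the conditional expectation in $L^2(\mu_0)$ for the partition of $M$ into these arcs and the remaining points. We call $P$ a {\em leaf average}, and $c_-(P,F_G^1)$ its {\em cost}. Stable leaf averages are defined in the same way, with cost $c_+$. Costs are finite by uniform contraction on the double.

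If we add small insertions supported in a given compact set, then the same disc and the same length define a leaf average $P'$ for the new flow. We call it the continuation of $P$. As the insertions tend to zero, the arcs and the conditional densities converge. So $P'H\to PH$ almost everywhere for continuous $H$, and hence $P'\to P$ strongly. The costs converge as well, because each term of the series converges and the terms decay exponentially, uniformly in the perturbation.

\begin{lemma}\label{LmSpan}
In the setting of Proposition \ref{PrComp} there is a finite set $\mathcal L_k$ of leaf averages with the following property. Every $H\in L^2(\mu_0)$ which vanishes outside $M_k$ and satisfies $\EXP_{\mu_0}(H\,|\,\cI_k)=0$ belongs to the closure of $\sum_{P\in\mathcal L_k}(1-P)L^2(\mu_0)$.
\end{lemma}

\begin{proof}
Cover $M_k$ by the interiors of finitely many unions of unstable arcs as above, and do the same with stable arcs. Let $\mathcal L_k$ be the set of the corresponding leaf averages. A function orthogonal to $\sum(1-P)L^2$ is fixed by all $P\in\mathcal L_k$. By absolute continuity, it is essentially constant on almost every stable leaf and almost every unstable leaf in $M_k$. By Proposition \ref{PrComp} its restriction to $M_k$ is $\cI_k$-measurable. So it is orthogonal to $H$.
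\end{proof}

\subsection{Proof of Theorem \ref{ThMain}}
Fix a dense sequence $H_1,H_2,\dots$ in $L^2(\mu_0)$. Choose sets $B_k$ as in Proposition \ref{PrComp} with $\mu_0(M_k)\ge1-1/q_k$. We construct admissible functions $G_0=E,G_1,G_2,\dots$, and write $F_k=F^1_{G_k}$, $\mu_k=\mu_{G_k}$.

To pass from $G_{k-1}$ to $G_k$ we use homoclinic orbits which have not been used before. Along them we insert $\epsilon K$ and $\sqrt2\,\epsilon K$ for each $K\in\cK_k$, and one function which is generic on $B_k$. These insertions can be taken arbitrarily small, with support in a fixed compact set. By Lemma \ref{LmAdm}, $G_k$ is admissible, and so Proposition \ref{PrComp} applies to it. We require that $\beta_{G_k}$ converge in $C^\infty(M)$ to a contact form $\beta$ close to $\beta_0$, and that $1/2\le d\mu_k/d\mu_0\le2$. Let $F$ and $\mu$ be the time one map and the normalized volume of $\beta$. After each step we impose finitely many further smallness conditions on all the later steps, as follows.

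\medskip\noindent{\bf Property (a).} For $i\le k$ put $H_{i,k}=1_{M_k}(H_i-\EXP_{\mu_0}(H_i\,|\,\cI_k))$. Since $M_k\in\cI_k$, Lemma \ref{LmSpan} gives functions $U_{i,P}$ such that
\begin{equation}\label{EqCert}
\Big\|H_{i,k}-\sum_{P\in\mathcal L_k}(1-P)U_{i,P}\Big\|_{L^2(\mu_0)}<\frac1k.
\end{equation}
We continue each $P\in\mathcal L_k$ through all the later steps. We take step $j$ so small that it raises the cost by less than $2^{-j}$, and moves the images of $H_1,\dots,H_j$ by less than $2^{-j}$. We also require that all the later steps together change the sum in \eqref{EqCert} by less than $1/k$. Then the continuations of $P$ converge strongly to a conditional expectation $P_\infty$. The corresponding measures on $M\times M$ converge weakly, and $F_j^{\pm n}\to F^{\pm n}$ uniformly for each $n$. By Fatou's lemma, $P_\infty$ has finite cost for $F$.

Let $A$ belong to the Pinsker $\sigma$-algebra of $(F,\mu)$. By Lemma \ref{LmPinsker}, $P_\infty1_A=1_A$ for all these operators. Hence $|\int_AH_{i,k}\,d\mu_0|\le2/k$. Since $\bigcap_k\cI_k$ is trivial, $H_{i,k}\to H_i-\mu_0(H_i)$ in $L^2$ as $k\to\infty$. So $1_A$ is orthogonal to all functions of zero mean, and $F$ is K.

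\medskip\noindent{\bf Property (b).} We check the hypotheses of Proposition \ref{PrSlow} for the functions $a_k$ of Proposition \ref{PrFiber}. Conditions (A1) and (A4) follow from $\mu\le2\mu_0$.

Suppose that $n_0,\dots,n_{k-1}$ and $G_{k+1}$ have been chosen. By Proposition \ref{PrComp} and the ergodic theorem, the frequency of $\{a_k=a\}$ along the $F_{k+1}$-orbit of almost every point of $M_{k+1}$ converges to
$$\mu_{k+1}(a_k=a\,|\,\cI_{k+1})\le4\,\nu(a_k=a\,|\,\cI_{k+1}).$$
By \eqref{EqLabels}, as $n_k\to\infty$ the integral in (A2) for $(F_{k+1},\mu_{k+1})$ has upper limit at most $16/q_k+2/q_{k+1}<\eps_k$. Fix $n_k$ for which this integral is less than $\eps_k$. This determines $N_k$. The left hand side of (A3) vanishes for $F_{k+1}$, since $a_{k+1}$ is $\cI_{k+1}$-measurable.

The left hand sides of (A2) and (A3) depend continuously on the contact form, as one sees by approximating indicators by continuous functions. So (A2) and (A3) hold for $(F,\mu)$ if the later steps are small enough.

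\medskip\noindent{\bf Property (c).} The map $F_k$ has a nonconstant invariant indicator function. Let $H$ be a smooth function close to it in $L^2$. The covariance of $H$ and $H\circ F_k^n$ is bounded below by a positive constant, uniformly in $n$. For some $n$ it therefore exceeds $k\psi(n)\|H\|_{C^k}^2$. We take the later steps so small that this inequality holds for $(F,\mu)$. As $k$ is arbitrary, (c) follows.

\medskip
Finally, by Gray's stability theorem a diffeomorphism $C^\infty$ close to the identity pulls $\beta$ back to $\kappa\beta_*$, with $\kappa$ close to $1$. All forms on the segment from $\beta_*$ to $\beta$ are reversed by $\sigma$. Gray's vector field is determined by the corresponding path of contact structures, so it is $\sigma$-invariant. Hence $\kappa\circ\sigma=\kappa$. \qed

\subsection{Examples and open questions}
Besides the cases of Corollary \ref{CrMain}, Theorem \ref{ThMain} applies to all compact rank one symmetric spaces of dimension at least $8$, and to the prequantization bundle of every closed connected integral symplectic manifold of dimension at least $14$. By \cite{Pes77, OW98}, our non Bernoulli examples have zero Lyapunov exponents other than the one in the flow direction.

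The construction leaves the following questions open.

(a) Is there a closed {\em Riemannian} manifold whose geodesic flow is K but not Bernoulli? Our perturbations are localized in the phase space, so the method gives only Finsler metrics.

(b) What is the smallest number of degrees of freedom for which a Reeb flow can be K but not Bernoulli? It lies between $3$ and $8$.

(c) Can such a flow be polynomially mixing and satisfy the central limit theorem, like the volume preserving examples of \cite{DDKN1, DDKN2}?

\appendix
\section{Filling a symplectic manifold by a ribbon domain}
We use the notation of Definition \ref{DfRibbon}. An orbit of $\beta_*$ preserved by $\sigma$ would be reversed by it, and so would contain a fixed point. Thus $\sigma$ induces an antisymplectic involution of $Q$ without fixed points.

\begin{proposition}\label{PrFill}
An open subset of $Q$ of full measure is symplectomorphic to a ribbon domain $U$, so that over $U$ the flat connection $\beta_*-\lambda_V$ has trivial holonomy along $\Sigma$. The reverser acts on $U$ by
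\begin{equation}\label{EqMirror}
(\xi,J,\varphi,u)\mapsto(-\xi,-J,\varphi,\bar u),
\end{equation}
covering an involution of $\cJ$ which moves each rectangle and each strip off itself.
\end{proposition}

\begin{proof}
{\bf Step 1: blocks.} Tubular neighborhoods of $\Sigma\subset\reals^3$ and of two circles in $\reals^2$ give an open embedding $\Sigma\times\Tor^2\times\reals^m\to\reals^{d-1}$. Identify $\complex^m$ with $T^*\reals^m$ so that complex conjugation changes the sign of covectors. The cotangent lift $e_1:V\to T^*\reals^{d-1}$ is an exact symplectic embedding, and it intertwines \eqref{EqMirror} with the change of sign of covectors. The same is true of
$$e_r(\xi,J,\varphi,u)=\sqrt r\;e_1(\xi/r,\,J/r,\,\varphi,\,u/\sqrt r),\qquad r>0.$$

Let $L=\{\xi=0,J=0,u=0\}=\Sigma\times\Tor^2$. A {\em block} of size $r$ and sign $\pm$ consists of the {\em body}
$$\{|\xi|\le r,\ |u|^2\le r,\ J\in\pm r([1,2]\times[-1,1])\}$$
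and three {\em tails}. A tail is the set where $\xi=0$, $u=0$ and $J$ runs over the segment from $0$ to $\pm r(1,j/2)$, with $j=-1,0,1$ for the first, second and third tail. It has dimension $5$, and we call $L$ its {\em end}.

The image of a block under $e_r$ lies in a ball of radius ${\rm const}\cdot\sqrt r$, and the body fills a fixed proportion of this ball. So every Darboux ball in $Q$ contains a block whose body fills that proportion of it. We regard each tail as carrying the germ of the embedding of $V$ along it. We will move the tails separately, together with these germs, and discard those which are not used.

\medskip\noindent{\bf Step 2: moving the ends.} Let $\cU\subset Q$ be open and connected. Call a germ of an embedding along $L$ {\em standard in $\cU$} if it has the form $\iota\circ e_r$, where $\iota$ is a Darboux chart on a ball such that $\cU$ contains $\iota(0)$ and all the sets $\iota(e_s(L))$, $0<s\le r$. The ends of a block are standard in the complement of its body, because $e_s(L)$ lies in the zero section of $T^*\reals^{d-1}$, which the body misses.

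Any two germs standard in $\cU$ are related by a compactly supported Hamiltonian diffeomorphism of $\cU$. Indeed, the path $s\mapsto\iota\circ e_s$ is exact. So near $L$ it is generated by a Hamiltonian, which can be cut off inside $\cU$. This makes the two sizes equal and as small as we wish. It remains to recall that two Darboux charts centered in $\cU$ agree near $0$ after a compactly supported Hamiltonian isotopy.

\medskip\noindent{\bf Step 3: joining tails.} Suppose that we are given finitely many pairs of tails, the two tails of a pair having different directions in the $J$-plane. Suppose that the tails lie in $\cU$, except where they are attached to the bodies, and that their ends are standard in $\cU$. By Step 2 we move the two ends of each pair to the same germ, using disjoint locations for different pairs. Near their common end the two tails then meet only along $L$. Together they form a copy of $L\times\ell$, where $\ell$ is a broken segment through $J=0$, and they carry one germ of a symplectic immersion of $V$.

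Since $5+5<\dim Q$, small Hamiltonian perturbations of the individual tails, fixed near their boundaries, remove all the other intersections. Each immersion is now injective on $L\times\ell$, and hence on a neighborhood of it. We restrict it to the {\em tube} on which $J$ lies in a thin strip around $\ell$ joining the two rectangles, while $|\xi|$ and $|u|^2$ are at most a small constant. Thin tubes are pairwise disjoint and meet the bodies only at their two faces.

\medskip\noindent{\bf Step 4: exhaustion.} Suppose that we have a finite chain of bodies and tubes with connected complement. Suppose also that it has one free tail, whose end is standard in a small closed Darboux ball $D$ outside the chain. At the beginning the chain is a single body, and the free tail is its second tail, moved by Step 2.

By the Vitali theorem there are finitely many disjoint closed Darboux balls which avoid the chain, the free tail and $D$, and which cover a quarter of the volume outside the chain. Put a block of sign $+$ in each of them. Let $\cU$ be the complement of the chain and of the new bodies. It is connected, since a body is a closed tubular neighborhood of a submanifold of codimension at least two.

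Use Step 3 to join the free tail to the first tail of the first new block, and the second tail of each new block to the first tail of the next one. The second tail of the last block is the new free tail. Before thickening, move its end into a very small Darboux ball in $\cU$ disjoint from the other tails, and put this tail in general position. Take the tubes so thin that they avoid it and its ball. Removing thin tubes does not disconnect $\cU$, so the induction continues. At each stage the uncovered volume decreases by a fixed factor. In the limit, the interiors of the bodies and tubes, together with the open faces between them, form a ribbon domain of full measure.

If there is a reverser, we choose all Darboux balls disjoint from the mirrors of the chosen balls, and we duplicate each operation by $\sigma$. General position is applied to the mirror tails as well, which is possible since $\sigma$ has no fixed points. The mirror of a block is a block of the opposite sign, on which $\sigma$ is given by \eqref{EqMirror}. We obtain two chains. To connect them, at the beginning we join the first tail of the initial block to the mirror of its third tail, and add the mirror tube.

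Finally, over the Darboux ball of the initial block, $\beta_*$ is the sum of $dt$ and the Liouville form of $T^*\reals^{d-1}$, in a suitable trivialization. Since $e_r$ is exact, the connection $\beta_*-\lambda_V$ has trivial holonomy over the initial body. As $\cJ$ is connected, the holonomy along $\Sigma$ is trivial everywhere.
\end{proof}

\end{document}
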